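\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{mth}{Theorem}
\newtheorem{mlem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\renewcommand{\d}{{\partial}}
\newcommand{\Lap}{\Delta}

\begin{document}

\title{On the droplet at singular points in the random normal matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the droplet of a real-analytic subharmonic potential has finitely many components and is bounded by finitely many analytic arcs. This extends Sakai's regularity theorem to boundary points where the equilibrium density vanishes. The zeros may be of any order and shape, and need not be isolated. The proof rests on the argument principle, on a group of symplectic reflections attached to the free boundary, and on a Phragm\'en--Lindel\"of theorem for the surface obtained by iterating these reflections.
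\end{abstract}
\maketitle

The eigenvalues of a random normal $n\times n$ matrix with potential $Q$ behave like $n$ repelling charges in the field $nQ$. As $n\to\infty$ they fill a compact set $S$, the \textit{droplet}, with density $\Lap Q$. The study of the system near $\d S$ begins with the shape of that boundary. For real-analytic $Q$ this is described by Sakai's theorem, provided that $\Lap Q>0$.

Ameur and Seo \cite{AS} studied zeros of $\Lap Q$ in the interior of $S$, and asked what happens at zeros on the boundary. At such points Sakai's theorem does not apply, and it is not even clear that $S$ cannot break up into infinitely many pieces. We show that it cannot, for every real-analytic subharmonic potential.

\begin{rem}
For Hermitian matrices, the support of the equilibrium measure of a real-analytic potential consists of finitely many intervals \cite{DKM}. Our result is a planar counterpart. In the language of free boundaries, it says that the coincidence set of a real-analytic superharmonic obstacle has locally finite topology.
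\end{rem}

\subsection*{Notation}
We put $\Lap=\d\bar\d$. The Riemann sphere is $\hat\C$, and $D(a,r)$ is an open disk. The letters $C,\eps,\delta$ denote positive constants which may change. A \textit{unit} is a holomorphic germ which does not vanish at the origin. A \textit{Puiseux series} is a convergent series in $e^{-\zeta/n}$, for some $n$, with finitely many negative powers. A finite sum is called a \textit{Puiseux polynomial}.

\section{Introduction; Main Results}

\subsection{Potential and droplet}
Let $Q$ be lower semi-continuous, finite on some open set, and such that $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $\check Q$ be the largest subharmonic minorant of $Q$ which is at most $\log|z|^2+O(1)$ at infinity. The \textit{coincidence set} $S^*=\{Q=\check Q\}$ is compact. We assume that
$$Q\text{ is real-analytic and subharmonic in a neighbourhood of }S^*.$$
On $S^*$ itself the inequality $\Lap Q\ge0$ is automatic. Near $S^*$ the function $u=Q-\check Q$ is of class $C^{1,1}$ and solves
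\begin{equation}\label{obst}
u\ge0,\qquad \Lap u=\Lap Q\cdot\chi_{\{u>0\}}.
\end{equation}
The droplet $S$ is the support of the measure with density $\Lap Q\cdot\chi_{S^*}$; see \cite{HM,ST}. For any local solution of \eqref{obst} we write $\Omega=\{u>0\}$ and $K=\{u=0\}$.

\subsection{Rescaling}
Suppose that $0\in\d\Omega$. Then $\Lap Q$ vanishes at $0$ to some finite order $d-2\ge0$. Subtracting a harmonic function from $Q$ does not affect \eqref{obst}, so we assume $Q=O(|z|^d)$. Harnack's inequality gives $u=O(|z|^d)$ and $\nabla u=O(|z|^{d-1})$.

We put $z=e^{-\zeta}$, $\zeta=t+i\theta$, so that rescaling about $0$ becomes translation in $t$. Substituting $\zeta-2i\Theta$ for $\bar\zeta$ in $\d_\zeta Q$ and in $\d_\zeta\bar\d_\zeta Q$, we obtain holomorphic functions $P(\zeta,\Theta)$ and $f(\zeta,\Theta)$ with
$$\d_\Theta P=-2if,\qquad f(\zeta,\theta)\ge0.$$
The function $e^{d\zeta}P$ is holomorphic in $(e^{-\zeta},\Theta)$. At $e^{-\zeta}=0$ it reduces to a non-constant function $\Gamma(\Theta)$. Our main object is
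$$F=\d_\zeta(Q-u)=O(e^{-dt}).$$
It is locally Lipschitz, holomorphic in $\Omega$, and equal to $P(\zeta,\theta)$ on $K$.

A \textit{critical value} is a Puiseux series $P(\zeta,\Theta(\zeta))$, where $f(\zeta,\Theta(\zeta))=0$ and $\Theta(\zeta)$ has a real limit. There are finitely many of them.

\subsection{Main structural lemma}
We call a closed set $\calE$ \textit{connected at infinity} if, for all large $T$, the set $\calE\cap\{t\ge T+1\}$ lies in one component of $\calE\cap\{t\ge T\}$.

\begin{mlem}\label{main}
For large $t$, the set $\bar\Omega$ is a disjoint union of finitely many closed sets which are connected at infinity; we call them \emph{ends}. Let $\gamma$ be a Puiseux series and $\nu$ a rational number, and pass to a finite cover of the cylinder on which $e^{\nu\zeta}(F-\gamma)$ is single-valued. Then this function converges in $\hat\C$ as $t\to\infty$, uniformly on each end.
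\end{mlem}

\subsection{Finiteness results}

\begin{mth}\label{local}
Let $Q$ be real-analytic and subharmonic near $z_0$, let $u\in C^{1,1}$ solve \eqref{obst} there, and let $z_0\in\d\Omega$. For small $r_0$, the set $\Omega\cap D(z_0,r_0)$ is either the punctured disk or a finite disjoint union of curvilinear sectors
$$\{z_0+re^{i\theta}\,;\ 0<r<r_0,\ a_k(r)<\theta<b_k(r)\}.$$
The functions $a_k,b_k$ are real-analytic on $(0,r_0)$. As $r\to0$ they have limits $a_k(0)<b_k(0)$, and $ra_k'(r)$ and $rb_k'(r)$ tend to $0$. Any two of the bounding curves are equal or disjoint.
\end{mth}

Covering $\d S^*$ by finitely many such disks, we obtain the global statement.

\begin{mth}\label{global}
Let $Q$ be real-analytic and subharmonic near $S^*$. Then $S^*$, $S$ and their complements have finitely many components, and $S$ is the closure of the interior of $S^*$. The boundaries $\d S^*$ and $\d S$ are finite unions of points and arcs. Each arc is real-analytic except at its endpoints, and of class $C^1$ up to the endpoints.
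\end{mth}

\begin{ex}
The hypothesis holds if each zero of $\Lap Q$ on $S^*$ is non-degenerate in the sense of \cite{AS}, that is, has a positive definite leading form. This covers the figure 8 of $|z|^4-\sqrt2\re z^2$, mentioned in \cite{AS}. It also holds when $Q$ is a sum of squared moduli of holomorphic functions plus a harmonic function, and when $\Lap Q\ge0$ vanishes along curves, which may be singular.
\end{ex}

\subsection{Comments}
When $\Lap Q(z_0)>0$, Theorem \ref{local} is due to Sakai \cite{S1,S2}, after work of Caffarelli and Rivi\`ere \cite{CR}. His theorem underlies \cite{AKMW,HM,LM}. For smooth potentials, infinitely many components can occur \cite{Sch}. We use Sakai's theorem in the following form. Near a point of $\d\Omega$ where $\Lap Q>0$, the set $\d\Omega$ is a point, a regular analytic arc, two such arcs tangent to each other, or an analytic cusp pointing into $\Omega$. Moreover $F$ continues analytically from $\Omega$ across the arcs, and is holomorphic in a uniformizing parameter at a cusp.

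Much less is known at zeros of $\Lap Q$. Yeressian \cite{Y} and Liu \cite{Li} treat the right hand sides $|x|$ and $|z|$, and show that the free boundary is a graph near points of lowest energy. Graven and Makarov \cite{GM} study quadrature domains for power weights, where corners appear. Vardakis and Volberg \cite{VV} consider holomorphic functions with boundary values $\Phi(z,\bar z)$ on a Jordan arc, and obtain analyticity outside a set of harmonic measure zero. We know of no earlier finiteness theorem for general zeros.

Several ideas are borrowed. The squaring device in Lemma \ref{chart} is in the spirit of Lewy \cite{Le} and Sakai; see also \cite{FSV}. Groups generated by involutions near a complex tangency go back to Moser and Webster \cite{MW}. Lemma \ref{unfold} is a version, for a surface with infinitely many sheets, of Ilyashenko's quasianalyticity argument \cite{I}. Kaiser \cite{Ka} combined that argument with iterated reflection at analytic corners.

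We do not claim that the arcs are analytic at their endpoints. We also leave open the case where $\Lap Q$ takes negative values arbitrarily close to $z_0$. Theorem \ref{local} shows that the rescaled droplets converge to a finite union of sectors and rays. This is the geometric input for the boundary scaling limits asked about in \cite{AS}, which are not treated here.

\subsection{Plan of the paper}
Lemma \ref{main} is proved in Section \ref{Sec2}. In Section \ref{Sec3} we expand $F$ along an end and distinguish three cases. In Section \ref{Sec4} we reduce Theorem \ref{local} to the vanishing of certain holomorphic functions $B_j$. Section \ref{Sec5} shows that they vanish if the expansion can be continued to all orders. Section \ref{Sec6} treats the case where it stops.

\subsection{Convention}
All statements concern large $t$. A function is \textit{subexponential} if it is $O(e^{\eps t})$ for every $\eps>0$.

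\section{Counting zeros}\label{Sec2}

\subsection{An area estimate}

\begin{lem}\label{area}
There is $c>0$ such that, for $\zeta\in\Omega$, the component of $\Omega\cap D(\zeta,1)$ containing $\zeta$ has area at least $c$.
\end{lem}

\begin{proof}
Let $U$ equal $u$ on this component and $0$ elsewhere. Let $a(\rho)$ be the relative area of $\{U>0\}$ in $D(\zeta,\rho)$, and put $m(\rho)=\sup U/(\rho^2\sup f)$, the suprema being taken over that disk. Then $m(1)\le C$.

The normalized translates of $f$ form a compact family of non-zero analytic functions, so they satisfy uniform doubling and Remez inequalities. Since $U$ is subharmonic, $m(\rho/2)\le Ca(\rho)m(\rho)$. The integral of $\Lap U$ over $D(\zeta,\rho/2)$ is at most $C\sup U$, so $a(\rho/2)^k\le Cm(\rho)$ for some fixed $k$. If $a(1)$ is small, then $a(1/2)$ and $m(1/2)$ are small, and by induction $a$ and $m$ stay small at all dyadic radii. This gives $u(\zeta)=0$, a contradiction.
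\end{proof}

\subsection{The argument principle}
We work on a finite cover of the half-cylinder, or on a half-strip. Let $W\subset\Omega$ be open with $\d W\subset K$, and redefine $F$ as $P(\zeta,\theta)$ off $W$. Let $\gamma=O(e^{Ct})$ be holomorphic, and put
$$h=F-\gamma,\qquad E(t,\theta)=P(\zeta,\theta)-\gamma(\zeta).$$
In the case of a strip we assume that the sides lie off $W$, and that $e^{d\zeta}h$ has non-zero limits along them.

Suppose that, near each direction $\theta'$ at which the complement of $W$ accumulates,
\begin{equation}\label{fact}
E=v\prod_i(\theta-g_i(t)),\qquad \nabla\log v=O(1),\quad g_i\to\theta',\quad g_i'=o(1/t).
\end{equation}
If $\gamma$ is a Puiseux series, this holds by the theorems of Weierstrass and Puiseux, and the roots $g_i$ are Puiseux series in $e^{-t}$. We call $\gamma$ \textit{tame} if each root either satisfies $|\im g_i|\ge e^{-Ct}$, or is real, simple, and at distance at least $e^{-Ct}$ from the other roots. Along a real root $g$ we have $(1+ig')\d_\theta E=-2if$. Hence $f>0$ along the real roots of a tame $\gamma$.

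Let $2\pi w(t)$ be the increment of $\arg h$ along the cross-section at $t$. If $h$ has no zeros off $W$, the Cauchy--Riemann equations give
\begin{equation}\label{jensen}
2\pi w(t)=\frac d{dt}\int\log|h|\,d\theta+\int_{W^c}\bigl(\d_\theta\arg h-\d_t\log|h|\bigr)\,d\theta .
\end{equation}
If $|\im g_i|\ge e^{-Ct}$ for all $i$, the last integral is bounded. Indeed, a root contributes at most $\pi+C|g_i'|\log(1/|\im g_i|)=\pi+o(1)$. Since $\log|h|\le Ct$, averaging in $t$ shows that $\liminf w(t)\le C$.

\begin{lem}\label{zeros}
Let $\gamma$ be tame, and suppose that $h$ vanishes on no open subset of $W$. Then $h$ has no zeros in $\bar W$ for large $t$.
\end{lem}

\begin{proof}
Fix a large integer $N$ and put $h_\tau=h-\tau e^{-N\zeta}$. Here $\tau$ is small and lies on one of eight equally spaced rays in general position.

Off $W$ the perturbation is negligible, except very close to a real root $g$. There $E=-2if\cdot(\theta-g)(1+o(1))$ is nearly imaginary, while $\tau e^{-N\zeta}$ is not. Thus $h_\tau$ has no zeros off $W$ for $t\ge t_0$, with $t_0$ independent of $\tau$. The real root is in effect moved off the axis by at least $|\tau|e^{-Ct}$. So $\liminf w_\tau\le C$, with $C$ independent of $\tau$.

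The zeros of $h$ on $\d W$ lie on real roots, where Sakai's theorem applies. We can therefore choose $t_0$ so that $h$ is piecewise analytic near each of its zeros on the section $t=t_0$. Then $w_\tau(t_0)$ stays bounded as $\tau\to0$. By the argument principle, the number of zeros of $h_\tau$ in $W\cap\{t>t_0\}$ is bounded uniformly in $\tau$.

Zeros of $h$ in $W$ persist under the perturbation. Near a zero on $\d W$, Sakai's theorem shows that $h$ maps $W$ onto a set containing a small sector with vertex $0$ and opening close to $\pi/2$ or larger. Such a zero therefore gives rise to a zero of $h_\tau$ in $W$, for all small $\tau$ on at least one of the eight rays. So there are finitely many zeros of each kind.
\end{proof}

\begin{lem}\label{curves}
Consider the curves $\theta=g(t)$, where $g$ is a bounded real Puiseux series in $e^{-t}$. All but countably many of them are disjoint from $\d\Omega$ for large $t$.
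\end{lem}

\begin{proof}
Define $\gamma(\zeta)=P(\zeta,g(T))$, where $\zeta=T+ig(T)$. This is a Puiseux series, and $F=\gamma$ where the curve meets $K$. If $\gamma$ is not tame, then $E$ has a multiple real root. Then $f$ vanishes along this root, and $\gamma$ is a critical value. Only countably many $\gamma$ agree with $F$ on an open subset of $\Omega$, and each $\gamma$ comes from countably many curves. To the remaining $\gamma$ we apply Lemma \ref{zeros} with $W=\Omega$.
\end{proof}

\subsection{The proof of Lemma \ref{main}}
Choose finitely many closely spaced rays $\theta=\text{const}$, each eventually disjoint from $\d\Omega$. By Lemma \ref{area}, each $\zeta\in\Omega$ is joined to one of them within $\Omega\cap D(\zeta,1)$. Call two rays in $\Omega$ equivalent if, for every $T$, they lie in the same component of $\bar\Omega\cap\{t\ge T\}$. The equivalence classes define the ends.

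Put $R=e^{\nu\zeta}(F-\gamma)$. On $K$ this equals $e^{\nu\zeta}E$, which is globally subanalytic in $(e^{-t},\theta)$. By uniform finiteness \cite{DM}, there is $N_0$ such that, for almost every $c$, the equation $e^{\nu\zeta}E=c$ has at most $N_0$ solutions. The variation of $\arg(e^{\nu\zeta}E-c)$ on cross-sections is also uniformly bounded. So \eqref{jensen}, applied to $\gamma+ce^{-\nu\zeta}$, gives $\liminf w(t;c)\le C$ with $C$ independent of $c$.

By the degree formula for Lipschitz maps, $R$ takes almost every value $c$ at most $C+N_0+|w(t_0;c)|$ times in $\Omega\cap\{t>t_0\}$. The winding number of a rectifiable curve is integrable in $c$. Hence
\begin{equation}\label{sph}
\iint_{\Omega\cap\{t>t_0\}}\frac{|R'|^2}{(1+|R|^2)^2}\,dt\,d\theta<\infty .
\end{equation}

Fix $c\in\C$. We claim that for almost every $\rho>0$ the set $Z_\rho=\{|R-c|=\rho\}\cap\bar\Omega$ is bounded. For all but finitely many $\rho$, the set $\{|e^{\nu\zeta}E-c|=\rho\}$ consists, for large $t$, of finitely many curves as in Lemma \ref{curves}. Thus $Z_\rho\cap\d\Omega$ is bounded for almost every $\rho$.

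By \eqref{sph} and the coarea formula, for almost every $\rho$ the set $Z_\rho\cap\Omega$ is a smooth curve whose image under $R$ has finite length. It therefore has only finitely many closed components. By the coarea formula again, the length of $Z_\rho\cap\Omega\cap\{t<T\}$, integrated over a compact interval of $\rho$, is $O(\sqrt T)$. If $Z_\rho$ were unbounded, this length would be at least $T-C$ for all $T$. The claim follows by Fatou's lemma.

Two different cluster values of $R$ on an end would be separated by such a circle, which contradicts connectedness. q.e.d.

\section{Expansion along an end}\label{Sec3}

We fix an end $\calE$ and put $W=\calE\cap\Omega$. Points of $\d W$ will be called \textit{boundary points}. If they form a bounded set, then $\Omega$ contains a punctured neighbourhood of $0$; we assume that they do not. We call $\calE$ \textit{cyclic} if its preimage in the $\zeta$-plane is connected at infinity. Otherwise we replace $\calE$ by a lift, which lies in a half-strip.

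By Lemma \ref{main}, $e^{d\zeta}F$ has a finite limit $Y_0$ on $\calE$. The boundary points therefore accumulate only in directions $\theta_j$ with $\Gamma(\theta_j)=Y_0$. The directions in which they do accumulate are called \textit{lines}. If $\calE$ is not cyclic, we denote the smallest and largest line by $\theta_0$ and $\theta_*$. They are distinct by Lemma \ref{area}.

\subsection{Three cases}
The \textit{exponent} of a function $h$ is the supremum of the $\nu$ such that $h=O(e^{-\nu t})$ on $\calE$.

By Weierstrass preparation, the equation
\begin{equation}\label{rooteq}
P(\zeta,\Theta)=F
\end{equation}
has finitely many roots $\Theta$ near $\theta_j$. Up to a unit, its discriminant is a product of factors $e^{d\zeta}(F-V_i)$, where the $V_i$ are critical values. Suppose that we express $e^{-\zeta}$ and $e^{d\zeta}F$ as holomorphic functions of two small variables $x,y$, so that the discriminant is a monomial times a unit. After replacing $x,y$ by suitable roots, the Abhyankar--Jung theorem \cite{PR} shows that the roots of \eqref{rooteq} are holomorphic in $(x,y)$. Their differences are then monomials times units.

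For instance, let $F_*$ be a Puiseux polynomial and $\lambda_0>d$ a rational number. If the exponent of $F-F_*$ exceeds $\lambda_0$, and those of all $F-V_i$ are smaller than $\lambda_0$, we can take
\begin{equation}\label{chartA}
x=e^{-\zeta/n},\qquad y=e^{\lambda_0\zeta}(F-F_*).
\end{equation}
The discriminant is then a power of $x$ times a unit.

\begin{lem}\label{cases}
One of the following holds.
\begin{enumerate}
\item[(O)] $F-V_i$ has infinite exponent for some $i$.
\item[(A)] All $F-V_i$ have finite exponent, and there are Puiseux polynomials $\gamma$ for which $F-\gamma$ has arbitrarily large exponent.
\item[(B)] There are a Puiseux polynomial $F_*$ and a number $\lambda\ge d$ such that $J=F-F_*$ satisfies $|J|=e^{-\lambda t+o(t)}$ uniformly on $\calE$. If $\lambda$ is rational, then $R=Je^{\lambda\zeta}$ tends to $0$ or to $\infty$.
\end{enumerate}
If $\calE$ is cyclic, the polynomials can be taken single-valued.
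\end{lem}

\begin{proof}
Start with $\gamma_0=0$. As long as $F-\gamma_k\sim c_ke^{-\lambda_k\zeta}$ with $\lambda_k$ rational and $c_k\ne0$, add this term to get $\gamma_{k+1}$. If the process stops at a finite exponent, Lemma \ref{main} gives (B). If it reaches exponent $\infty$, or if $\lambda_k\to\infty$, we have (O) or (A). On a cyclic end each $\lambda_k$ is an integer. It remains to exclude that the $\lambda_k$ increase to a finite limit on a non-cyclic end.

In that case every $F-V_i$ has exponent below the limit, since $V_i$ has only finitely many terms below it. So we have coordinates \eqref{chartA} with $F_*=\gamma_{k_0}$. Let $k\ge k_0$, and choose $D$ so that $D^{-1}\Z$ contains $1/n$, $\lambda_0$, the exponents occurring in $\gamma_k$, and all rational $\nu$ with $\nu(\theta_*-\theta_0)\in\pi\Z$.

At a boundary point,
$$F-\gamma_k=-2if\cdot(\theta-g(t))(1+o(1)).$$
Here $g$ is a root of $P-\gamma_k$ and is a series in $e^{-t/D}$, while $f$ is positive and comparable to a power of $e^{-t/D}$. The real part is $-2f\im g+o(|F-\gamma_k|)$. If $\lambda_k\notin D^{-1}\Z$, it must be $o(|F-\gamma_k|)$. Thus $c_ke^{-i\lambda_k\theta_j}$ is imaginary for both $\theta_0$ and $\theta_*$, and $\lambda_k(\theta_*-\theta_0)\in\pi\Z$. This contradicts the choice of $D$. The denominators therefore stay bounded, and the $\lambda_k$ cannot accumulate.
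\end{proof}

\subsection{The critical case}

\begin{lem}\label{caseO}
In case (O) we have $F=V_i$ on $\calE$ for large $t$.
\end{lem}

\begin{proof}
Put $h=F-V_i$ and $E=P-V_i$. By \eqref{fact}, the boundary points lie within $O(e^{-Nt})$ of the real roots of $E$, for every $N$.

There is only one real root in each direction. Indeed, the subharmonic function $v=Q-2\re\int_\infty^\zeta V_i$ has $\d v=E$, so it vanishes with its gradient along each real root. In a cusp between two roots, $v_+$ decays faster than any exponential by the Phragm\'en--Lindel\"of principle. Being subanalytic, $v$ is then eventually non-positive there, which contradicts Hopf's lemma.

Write $E=(\theta-g)^k\tilde E$ near a real root $g$. Along the root, $\arg\tilde E$ converges exponentially, and $|\nabla\log\tilde E|\le e^{Ct}$ within distance $e^{-Ct}$ of it. Cutting off near the roots, we find functions $b_1,b_2$ with the following properties. At the boundary points of each line, $\arg h-b_1$ is constant modulo $\pi$ and $\theta-b_2$ is constant. Moreover $b_1$ has finite Dirichlet integral, and the Dirichlet integral of $b_2$ over $\{t>t_1\}$ is $O(e^{-\eps t_1})$.

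Let $\psi=(N^{-1}\log|h|+t-t_1)_+$ on $\calE\cap\{t\ge t_1\}$. It vanishes at $t=t_1$ and has compact support, on which $h\ne0$. The Cauchy--Riemann equations and Stokes' theorem give
$$\iint_W|\nabla\psi|^2=\iint_W d\psi\wedge d(N^{-1}\arg h+\theta)=\iint_W d\psi\wedge d(N^{-1}b_1+b_2).$$
(The phase $\exp 2i(\arg h+N\theta-b_1-Nb_2)$ extends by constants off $W$.) Thus $\|\nabla\psi\|\le N^{-1}\|\nabla b_1\|+\|\nabla b_2\|$.

As $N\to\infty$, we have $\nabla\psi\to\nabla t$ wherever $h\ne0$. So $\{h\ne0\}\cap W\cap\{t>t_1\}$ has area $O(e^{-\eps t_1})$. By Lemma \ref{area}, $h=0$ in $W\cap\{t>t_1+1\}$ if $t_1$ is large.
\end{proof}

\subsection{Convergence of arguments}
We shall use Carleman's estimate. Let $w\ge0$ be subharmonic on a half-cylinder of circumference $\ell$, with a zero on every cross-section. By Wirtinger's inequality, its $L^2$-norm $n(t)$ over the cross-section satisfies $n''\ge(\pi/\ell)^2n$. So $w=O(e^{-\pi t/\ell})$, unless $w$ grows at least like $e^{\pi t/\ell}$. A non-cyclic end can be regarded as a subset of a long cylinder.

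\begin{lem}\label{PL}
Let $R$ be continuous and zero-free on $\calE$ and holomorphic in $W$, with $|\log|R||\le\eps t$. Suppose that the values of $R$ on $\d W$ avoid two disjoint sectors of opening $\omega>\eps\ell$. Then $R$ eventually avoids the middle half of one of them.

In particular, if $\log|R|=o(t)$ and $R/|R|$ has finitely many cluster values on $\d W$, then $R/|R|$ converges on $\calE$.
\end{lem}

\begin{proof}
Where $R$ lies in the $k$-th sector $\{\vartheta_k<\arg<\vartheta_k+\omega\}$, put $w_k=\im(e^{-i\vartheta_k}R)^{\pi/\omega}$. Put $w_k=0$ elsewhere. These functions are subharmonic.

The maximum of $w_2$ over cross-sections is convex in $t$. So either $w_2$ eventually vanishes, or it is positive somewhere on every late cross-section. In the second case $w_1$ has a zero on every late cross-section, and $w_1=O(e^{-\pi t/\ell})$. But $w_1\ge ce^{-\pi\eps t/\omega}$ where $R$ lies in the middle half of the first sector. The last statement follows because the cluster set of $R/|R|$ is connected.
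\end{proof}

\begin{lem}\label{argB}
In case (B), the function $L=\log J+\lambda\zeta$ has a continuous branch on $\calE$, and $\im L$ converges to a limit $\vartheta$. If $\calE$ is cyclic, then $\lambda$ is an integer.
\end{lem}

\begin{proof}
At a boundary point, $J=P-F_*$ is given by \eqref{fact}. Let $g_1$ be the root nearest to $\theta$. Along no sequence is $|J|$ comparable to a rational power of $e^{-t}$, so the same is true of $|\theta-g_1|$. Hence $|\theta-g_1|$ is much larger than $|\im g_1|$, and each other factor is asymptotic to $\theta-g_1$ or to $g_1-g_i$. So $J/|J|$ has finitely many cluster values on $\d W$.

Suppose that $\calE$ is cyclic and $\lambda\notin\Z$. Choose coprime integers $a$ and $q>1$ with $|q\lambda-a|$ arbitrarily small. The number of limiting directions of $J^qe^{a\zeta}$ on $\d W$ is bounded independently of $q$. By Lemma \ref{PL}, this function avoids a sector, so it has a continuous $q$-th root on $\calE$. On the $q$-fold cover, where $\calE$ is still connected at infinity, that root is a constant multiple of $Je^{a\zeta/q}$. This is absurd, since the latter function is not invariant under deck transformations.

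In all remaining cases we apply Lemma \ref{PL} to $R=Je^{\lambda\zeta}$.
\end{proof}

\section{Lines and reflections}\label{Sec4}

From now on we are in case (A) or (B). In case (A) we use the coordinates \eqref{chartA}. In case (B) we take $x,y$ to be monomials in $e^{-\zeta}$ and $J$, with rational exponents, which tend to $0$ on $\calE$:
\begin{align*}
y&=R^{\pm1/n},& x&=e^{-\zeta/n}y^{-k}&&\text{if $\lambda$ is rational,}\\
x&=(Je^{\nu_1\zeta})^{1/n},& y&=(Je^{\nu_2\zeta})^{-1/n}&&\text{if $\lambda$ is irrational.}
\end{align*}
Here $\nu_1<\lambda<\nu_2$ are rational.

The ratio of two different monomials tends to $0$ or $\infty$ on $\calE$. Any finite set of monomials tending to $0$ becomes holomorphic in $(x,y)$ when $n,k$ are large and $\nu_1,\nu_2$ are close to $\lambda$. Thus every non-zero convergent series in $x,y$ has a dominant monomial, and after a further change of this kind it is that monomial times a unit. In particular the Abhyankar--Jung theorem applies to \eqref{rooteq}.

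\subsection{The selected root}
At a boundary point near the line $\theta_j$, one of the roots of \eqref{rooteq} equals $\theta$.

\begin{lem}\label{root}
For large $t$ it is always the same root $\Theta_j$. If $\Theta$ is another root near $\theta_j$, then $\Theta-\Theta_j$ has a non-real limiting direction as $\zeta\in\calE$ tends to infinity in the direction $\theta_j$.
\end{lem}

\begin{proof}
Let $\Theta_j$ be a root which equals $\theta$ at arbitrarily late boundary points, and put $\rho=|\Theta-\Theta_j|$. Differences of roots are monomials times units, with convergent arguments. So after a positive normalization, $P(\zeta,\Theta_j+\rho v)-F$ converges to a polynomial $\Pi(v)$. This polynomial vanishes at $0$ and at $v_0=\lim(\Theta-\Theta_j)/\rho$.

At the boundary points just mentioned, $f(\zeta+i\rho v,\Theta_j+\rho v)\ge0$ for real $v$. Changing $\zeta$ by $O(\rho)$ moves the zeros of $f(\zeta,\cdot)$ by only $o(\rho)$. Hence $i\Pi'\ge0$ on the real axis, and $v_0$ cannot be real. If $\Theta$ were also selected at arbitrarily late points, then $i\Pi'$ would be real on the parallel line through $v_0$ as well. This is impossible for a non-constant polynomial.
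\end{proof}

Put $T_j=\zeta-i\Theta_j$. Both $T_j$ and $\Theta_j$ are holomorphic in $W$ and real at the boundary points of the line $\theta_j$, and $\Theta_j\to\theta_j$. Let $U_j$ be a narrow half-strip about the line. Each side of $U_j$ lies either in $W$ or off $\calE$. If only one side lies in $W$, we call the line a \textit{wall}; if both do, we call it \textit{interior}. By connectedness, a cyclic end has no walls, and a non-cyclic end has just the two walls $\theta_0,\theta_*$.

\begin{lem}\label{chart}
At a wall, $\d W$ is the graph $\theta=g(t)$ of a function which is holomorphic in a half-strip and tends to $\theta_j$.

At an interior line there are functions $A_j\to2\theta_j$ and $B_j\to0$, holomorphic in a half-strip and real on the real axis, with the following properties. The analytic curve
$$\Sigma_j:\quad(2\Theta-A_j(T))^2=B_j(T)$$
is the union of the image of $\calE\cap U_j$ under $(T_j,\Theta_j)$ and its complex conjugate. The complement of $W$ in $U_j$ lies in $\{(2\theta-A_j(t))^2\le B_j(t)\}$ and contains the segments where $B_j>0$. The function $B_j$ has arbitrarily large real zeros.
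\end{lem}

\begin{proof}
Extend $\Theta_j$ by $\theta$ off $W$, so that $T_j=t$ there. Then $T_j$ is continuous in $U_j$, and all preimages of non-real values lie in $W$, where $T_j$ is holomorphic.

At an interior line, $T_j=\zeta-i\theta_j+o(1)$, so $T_j$ has degree one over a smaller half-strip. Non-real values are thus taken exactly once. The fibre over a real number is connected. Otherwise it would split into two compact parts, each meeting $\bar W$, and each would contribute a positive degree. So the fibre is a point of $W$, or a vertical segment (possibly a point) off $W$.

Let $g^\pm=\Theta_j\circ T_j^{-1}$ in the upper and lower half-strip. Over a fibre in $W$, the functions $g^\pm$ continue each other analytically. As $T$ approaches any other real point, $\im g^\pm=\re T-\re\zeta\to0$. Hence
$$A_j=g^+(T)+\overline{g^-(\bar T)},\qquad B_j=\bigl(g^+(T)-\overline{g^-(\bar T)}\bigr)^2$$
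have imaginary parts tending to $0$ on the real axis, and they extend by reflection. We have $B_j\le0$ over fibres in $W$, and $B_j\ge0$ over the other fibres, whose lengths are $\sqrt{B_j}$. Both inequalities occur for arbitrarily large $t$: the first by connectedness, the second by the definition of a line.

At a wall the degree is one on one side of the real axis and zero on the other. So $T_j$ maps $W\cap U_j$ conformally onto a one-sided neighbourhood of the axis, and $g=\Theta_j\circ T_j^{-1}$ extends by reflection.
\end{proof}

At a wall we let $\Sigma_j$ be the graph $\Theta=g(T)$. Our goal is now to prove that
\begin{equation}\label{goal}
B_j=0\quad\text{identically, for every interior line.}
\end{equation}

\subsection{The reflections}
Complex conjugation of $(T_j,\Theta_j)$ defines an anti-holomorphic involution
$$\rho_j(\zeta,F)=(\zeta',F'),\qquad \zeta'=\bar\zeta+2i\bar\Theta_j,\quad F'=P(\zeta',\bar\Theta_j).$$
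It fixes the boundary points of the line $\theta_j$. Since $d\zeta\wedge dF=f\,d\zeta\wedge d(\zeta-2i\Theta_j)$ and $f$ is real at real points,
\begin{equation}\label{symp}
\rho_j^*(d\zeta\wedge dF)=-\overline{d\zeta\wedge dF}.
\end{equation}

In case (B), the function $F'-F_*(\zeta')$ is a convergent series in $\bar x,\bar y$ which equals $J$ at those boundary points. Its dominant monomial is therefore $\bar J$, and by \eqref{symp} the coefficient is $-1$. After adjusting $x,y$, we conclude that
\begin{equation}\label{refB}
\rho_j:\quad\zeta\mapsto\bar\zeta+2i\theta_j+\cdots,\qquad L\mapsto\bar L+2i\vartheta+\cdots,
\end{equation}
where the dots stand for convergent series in $\bar x,\bar y$ without constant term. Also $2\vartheta\equiv\pi+2\lambda\theta_j$ modulo $2\pi$, so that
\begin{equation}\label{comm}
\lambda(\theta_i-\theta_j)\in\pi\Z\quad\text{for all }i,j.
\end{equation}

\section{Unfolding}\label{Sec5}

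\subsection{Normal charts}
A \textit{wide domain} is a set $\{\re s>t_A,\ |\im s|<(\re s)^A\}$. In estimates on wide domains, $t$ stands for $\re s$, and $A$ is arbitrary.

A \textit{normal chart} is a pair of holomorphic coordinates $(s,\eta)$ with two properties. First, on $\calE$ we have $\eta=O(e^{-\eps t})$, and $s-\zeta$ is $O(\log t)$, is asymptotically real, and has oscillation $o(1)$ on unit disks. Second, for $s$ in wide domains and $|\eta|\le1$,
\begin{equation}\label{normal}
\rho_j(s,\eta)=(\bar s+2i\theta_j,\ c_j\bar\eta)+O(e^{-\eps t}),\qquad|c_j|=1.
\end{equation}

An \textit{approximant} is a holomorphic function $\gamma(s)=O(e^{-\eps t})$ on wide domains. The reflection $\rho_j$ takes its graph to another graph $\rho_j\gamma$, and we call $D_j\gamma=\rho_j\gamma-\gamma$ the \textit{defect}. Put $h=\eta-\gamma(s)$. By \eqref{normal} and Cauchy's estimates, for $|\eta|\le1/2$,
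\begin{equation}\label{lin}
h\circ\rho_j=c_j\bar h\,(1+O(e^{-\eps t}))+D_j\gamma(s\circ\rho_j).
\end{equation}

\begin{lem}\label{unfold}
Suppose that for every $N$ there is an approximant $\gamma_N$ whose defects are $O(e^{-Nt})$, and such that $\eta-\gamma_N(s)=O(e^{-Nt})$ on $\calE$. Then \eqref{goal} holds.
\end{lem}

\begin{proof}
Let $\calC$ be the image of $\calE$ in the $(s,\eta)$-space. For a word $g$ of length $|g|$ in the $\rho_j$, let $g\calC$ be the image of the part of $\calC$ where $t\ge t_*+|g|^{1/6}$. Each letter changes $t$ by $O(e^{-\eps t})$, and increases $|\im s|$ by at most a constant. Induction with \eqref{lin} and $N=2$ shows that these sets are well defined if $t_*$ is large, and that $|\eta|\le1/2$ on them. The same induction gives, for every $N$,
$$|\eta-\gamma_{N+1}(s)|\le C_Ne^{-Nt}\quad\text{on all the sets }g\calC.$$

Let $\delta_n(s)$ be the diameter of the set of $\eta$ such that $(s,\eta)\in g\calC$ for some $g$ with $|g|\le n$. Then $\delta_n\le1$ and $\delta_n\le2C_Ne^{-Nt}$, for all $n$.

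We claim that there is $r>0$ such that, if $\re s\ge t_*+(n+1)^{1/6}+1$,
\begin{equation}\label{sub}
\log\delta_n(s)\le\frac1{2\pi}\int_0^{2\pi}\log\delta_{n+1}(s+re^{i\varphi})\,d\varphi.
\end{equation}
By Lemma \ref{chart}, each point of $\calC$ lies on an analytic curve contained in some $\calC\cup\rho_j\calC$, which is proper over a disk of fixed radius $3r$ about its $s$-coordinate. Near a line we take a piece of $\Sigma_j$, and elsewhere a piece of $\calC$. A word $g$ with $|g|\le t^6$ acts on $s$ as an isometry up to $o(1)$. So each point of $g\calC$ above $s$ lies on such a curve in $g\calC\cup g\rho_j\calC$, proper over $D(s,2r)$. For two such curves, the logarithm of the largest distance between their points in a common fibre is subharmonic. This proves \eqref{sub}.

Let $s_0,s_1,\dots$ be the random walk whose steps are uniform on the circle of radius $r$, and put $t_k=\re s_k$. Let $\tau$ be the first $k$ with $t_k<t_*+(k+2)^{1/6}+1$. By \eqref{sub}, the process $\log\delta_{k+1}(s_k)+Nt_k$, stopped at $\tau$, is a submartingale. It is bounded above by $\log2C_N$. Since $\tau<\infty$ almost surely, we get
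$$\log\delta_1(s_0)+Nt_0\le N\,\mathbf E\,t_\tau .$$
The walk $t_k$ stays positive for $k$ steps with probability at most $Ct_0/\sqrt k$. Hence $\mathbf E\,t_\tau\le C+C\,\mathbf E\,\tau^{1/6}\le Ct_0^{1/3}$, where $C$ is independent of $N$. Letting $N\to\infty$, we find that $\delta_1(s_0)=0$ when $t_0$ is large.

Thus $\Sigma_j$ has only one point above each $s$. If $B_j$ did not vanish identically, then $\Sigma_j$ would have two sheets over $T_j$, and hence over $s$ by Rouch\'e's theorem.
\end{proof}

\subsection{The proof in case (A)}
Choose an integer $\lambda>2\lambda_0$ and a Puiseux polynomial $\gamma$ such that $J=F-\gamma$ has exponent larger than $\lambda+1$. Expanding in the coordinates \eqref{chartA}, we get
$$\zeta\circ\rho_j=\bar\zeta+2i\theta_j+O(e^{-\eps t}+e^{\lambda_0t}|J|),\qquad J\circ\rho_j=a_0+a_1\bar J+O(e^{2\lambda_0t}|J|^2).$$
Here $a_0$ and $a_1=O(e^{\lambda_0t})$ are Puiseux series in $e^{-\bar\zeta}$.

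Evaluation at the boundary points shows that $a_0=O(e^{-(\lambda+1-\lambda_0)t})$. Then \eqref{symp} gives $a_1=-1+O(e^{-\eps t})$, and a second evaluation gives $a_0=O(e^{-(\lambda+1)t})$. So $s=\zeta$, $\eta=e^{\lambda\zeta}J$ is a normal chart. If $\calE$ is cyclic, we work on a finite cover of the cylinder.

By (A) there are Puiseux polynomials $\gamma_N$ with $\eta-\gamma_N=O(e^{-Nt})$ on $\calE$. Their defects are Puiseux series. By \eqref{lin} these are $O(e^{-Nt})$ along a sequence of boundary points, and hence everywhere. Lemma \ref{unfold} gives \eqref{goal}. q.e.d.

\section{The case where the expansion stops}\label{Sec6}

We now assume (B). The leading term of $J$ may involve an irrational exponent or a power of $t$, and we have no explicit supply of approximants. We shall see that the relations among the $\rho_j$ decide whether they exist.

\subsection{The slow variable}
We begin with a simple fact. Let $\Phi$ be continuous and subexponential on $\calE$ and holomorphic in $W$. If $\calE$ is cyclic, assume also that $\Phi\to0$. Then
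\begin{equation}\label{decay}
\im\Phi=O(e^{-\eps t})\text{ on }\d W\quad\Longrightarrow\quad\Phi=\text{const}+O(e^{-\delta t})
\end{equation}
on every ray in $W$ which is not a line.

It suffices to show that $\im\Phi$ decays exponentially in $W$. In a strip this is the Phragm\'en--Lindel\"of principle. On a cylinder, consider $(\pm\im\Phi-Ce^{-\eps T})_+$ for $t>T$. It has a zero on every cross-section, since otherwise $\im\Phi$ would have a closed regular level curve, along which $\re\Phi$ would be strictly monotone. Now apply Carleman's estimate at $t=2T$.

In the rest of this subsection $\lambda$ is rational. Then $x$ is exponentially small, while $y\to0$ and $1/y$ is subexponential. At $x=0$, the map $\rho_j$ acts on $y$ as the reflection $\sigma_j$ in an analytic curve $\Gamma_j$ through $0$. The values of $y$ at the boundary points of the line $\theta_j$ are exponentially close to $\Gamma_j$. All these curves are tangent to the limiting direction of $y$.

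Let $w=w(y)$ be a coordinate in which one of the curves is the real axis and $\arg w\to0$ on $\calE$. On a non-cyclic end we take this curve to be $\Gamma_0$. The curves cannot all coincide, by \eqref{decay} applied to $w$. Let $p+1$ be the lowest order at which they differ, and put $\xi=w^{-p}$. Then $\re\xi\to+\infty$, and there are real numbers $\beta_j$, not all equal, such that
\begin{equation}\label{xi}
\xi\circ\sigma_j=\bar\xi+2i\beta_j+O(\xi^{-1/p}).
\end{equation}
In particular, $\im\xi\to\beta_j$ at the boundary points of the line $\theta_j$.

\begin{lem}
In case (B), the end is not cyclic.
\end{lem}

\begin{proof}
Otherwise $\lambda$ is an integer, by Lemma \ref{argB}. Choose a regular value $\beta$ of $\im\xi$ which lies between two of the $\beta_j$ and differs from all of them. For $t\ge t_0$ the level set $\{\im\xi=\beta\}$ avoids $\d W$, and by connectedness it is unbounded.

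Orient its components so that $\re\xi$ increases. None is closed, and none comes from infinity. So finitely many components, and at least one, run from the section $t=t_0$ to infinity. Their total intersection number with a late cross-section is not zero. But $\im\xi-\beta$ extends continuously, without new zeros, across the segments of Lemma \ref{chart}. So this intersection number is zero, a contradiction.
\end{proof}

\subsection{Two lemmas}
An \textit{expansion} is an asymptotic series in real powers $\zeta^\alpha$, $\alpha\to-\infty$, whose coefficients are polynomials in $\log\zeta$, and which is valid in every half-strip. A \textit{model curve} is a graph $L=\ell(\zeta)$ along which $x,y\to0$, where $\ell$ is holomorphic and has an expansion beginning with $a\log\zeta+c+o(1)$, with $a$ real and $\im c=\vartheta$.

Let $G$ be the group generated by the $\rho_j$. For $g\in G$, we denote by $D_g\ell$ the difference between the image of the graph under $g$ and the graph itself. We write $D_j$ when $g=\rho_j$.

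\begin{lem}\label{limit}
Let $m=\zeta^ae^{-\nu\zeta}$ be bounded, and let $\ell$ be a model curve. Suppose that each $e^{\nu\zeta}D_j\ell$ has an expansion, possibly zero, and that $D_j\ell=O(m)$. Then $(L-\ell)/m$ converges in $\hat\C$, uniformly on $\calE$.
\end{lem}

\begin{proof}
Fix $j$ and put $X_j=\frac12(L+\overline{L\circ\rho_j})$. In the coordinates $(T_j,X_j)$, the map $\rho_j$ is complex conjugation. Write the model curve as $X_j=\phi(T_j)+i\psi(T_j)$, with $\phi,\psi$ real on the real axis. Put
$$R_j=\frac{X_j-\phi(T_j)}{m(T_j)(1+k/T_j)},$$
where $k$ is real. This function is real at the boundary points of the line $\theta_j$. Up to an affine map and an error $o(1+|R_j|)$, it equals $(L-\ell)/m$.

\textit{Comparison curves.} Consider the curves $R_j=c$. If $m=1$, we take $|\im c|$ small. On the line $\theta_j$, the defect of such a curve vanishes for real $c$, and is comparable to $m$ otherwise. On another line, the defect is $e^{-\nu t}$ times an expansion whose coefficients are real-analytic in $c$.

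The part which is linear in $c$ is non-zero for all but at most one $k$. Indeed, if it vanished for two values of $k$, then $1/T_j$ would be formally real on the other line, whereas $\im T_j$ has a non-zero limit there. So for suitable $k$, these expansions are non-zero for all real $c$ outside a countable set, and for all complex $c$ outside a closed nowhere dense set. We call such $c$ admissible, after discarding those values which $R_j$ takes on an open set.

An admissible curve is the graph of a tame function $F=\gamma(\zeta)$. To see this, note that the roots in \eqref{fact} come from the roots of \eqref{rooteq} along the curve, so that $g_i'=O(e^{-\eps t}+|y|/t)$. The derivative $\d\Theta_i/\d L=J/(-2if)$ is a monomial times a unit. So the selected root is real, or has imaginary part at least $e^{-Ct}$, according to the defect. By Koebe's theorem, $|\d\Theta_i/\d L|$ is at most a constant times the distance from $\Theta_i$ to any other root. As the defects are small, Lemma \ref{root} shows that the imaginary part of that other root is comparable to this distance.

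We apply Lemma \ref{zeros} in a strip slightly wider than $[\theta_0,\theta_*]$. It shows that $R_j$ eventually omits each admissible value on $\calE$.

\textit{Local constancy.} By Baire's theorem, $R_j$ eventually omits two conjugate disks, centered at $c_0$ and $\bar c_0$. So $1/(R_j-c_0)$ is bounded on $\calE$ and on $\Sigma_j$. The sum and the product of its values on the sheets of $\Sigma_j$ are bounded holomorphic functions of $T$. Its translates are therefore equicontinuous up to the line $\theta_j$, from either side.

All limit functions are constant, by Hurwitz' theorem. (If $m=1$, they are constant because $\im(L-\ell)\to0$.) Letting $j$ vary, we see that in each closed region between two consecutive lines, $(L-\ell)/m$ is within spherical distance $o(1)$ of a function of $t$ alone.

\textit{Matching.} Let $\theta_j$ be interior. Where $B_j\le0$, the values of $R_j$ on the two sides agree. Each interval where $B_j>0$ is bounded. On it, the values on the two sides are real and continuous, and they agree at the endpoints. For large $t$ they avoid any given finite set of admissible real numbers. So their spherical distance tends to $0$. Finally, along the wall $\theta_0$ the function $R_0$ is real and eventually omits each admissible real number, so it converges.
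\end{proof}

\begin{lem}\label{linear}
Let $\Phi$ be continuous and subexponential on $\calE$ and holomorphic in $W$. Suppose that $\im\Phi=t^a(\beta_j+o(1))$ at the boundary points of each line $\theta_j$. If $a=-1$, suppose that these error terms, and the functions $\Theta_j-\theta_j$, are $O(t^{-\delta})$.

Put $b=(\beta_*-\beta_0)/(\theta_*-\theta_0)$, and let $M$ be $\zeta^{a+1}/(a+1)$, or $\log\zeta$ if $a=-1$. Assume that $(\Phi-bM-c)/\zeta^{a+1}$ converges in $\hat\C$, uniformly on $\calE$, for each real $c$. Then the limit is $0$ for some $c$, and
$$\beta_j=\beta_0+b(\theta_j-\theta_0)\quad\text{for all }j.$$
\end{lem}

\begin{proof}
Put $I=\im\Phi$. Comparison with $t^a\cos(\delta\theta)$ gives $I=O(t^a)$ in $W$. Consider the range $t_1\le t\le2t_1$, and let $r^2=o(1)$ bound the error terms and the functions $|\Theta_j-\theta_j|$ there.

At an interior line, take the difference of the values of $I$ at the points where $T_j=T$ and $T_j=\bar T$. This is harmonic for $\im T>0$, and $O(r^2t^a)$ on the real axis. So it is $O((r^2+\im T)t^a)$. With the interior gradient estimate, this gives
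$$I(t+i\theta_j+ir)-I(t+i\theta_j-ir)=O(rt^a).$$
Similarly, $I=\beta_jt^a+O(rt^a)$ at distance $r$ from a wall.

Now average $\d_t\re\Phi=\d_\theta I$ over each interval $(\theta_j+r,\theta_{j+1}-r)$. The average of $\re\Phi$ over such an interval differs from its value at the midpoint by $O(t^a)$. It follows that the increments of
$$\mathcal M(t)=\sum_j(\theta_{j+1}-\theta_j)\re\Phi\bigl(t+\tfrac i2(\theta_j+\theta_{j+1})\bigr)$$
in our range equal those of $(\beta_*-\beta_0)M(t)$, up to $O(t_1^a(1+rt_1))$. Summing over dyadic ranges, we find a real $c$ with
$$\mathcal M(t)=(\theta_*-\theta_0)(bM(t)+c)+o(t^{a+1}).$$

Put $\Phi_1=\Phi-bM-c$. Since $\im\Phi_1=O(t^a)$, the limit of $\Phi_1/\zeta^{a+1}$ is real or infinite. In the second case $\re\Phi_1$ has constant sign, by connectedness. In view of the formula for $\mathcal M$, the limit must be $0$.

Thus $\Psi=\Phi_1/\zeta^a$ is $o(t)$, and $\im\Psi\to\beta_j-b\theta_j$ on the line $\theta_j$. Lemma \ref{PL}, applied to $e^{\delta\Psi}$ with $\delta$ small, shows that these numbers are all equal.
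\end{proof}

\subsection{A dihedral subgroup}
By \eqref{refB}, each $g\in G$ induces an isometry of the $\theta$-axis, and $\rho_j$ induces the reflection in $\theta_j$. By \eqref{comm}, the numbers $\theta_j-\theta_0$ generate a discrete group $\alpha\Z$, $\alpha>0$. One of them is an odd multiple of $\alpha$. So some conjugate $\rho''$ of a generator induces the reflection in $\theta_0+\alpha$. Put $\rho'=\rho_0$. We can then write
$$\rho_j=\rho_j'\kappa_j,$$
where $\rho_j'$ is a word in $\rho',\rho''$, and $\kappa_j\in G$ induces the identity. Our aim is to show that each $\kappa_j$ is the identity map.

\begin{lem}\label{kernel}
Let $\kappa\in G$ induce the identity on the $\theta$-axis, and suppose that $\kappa\ne\mathrm{id}$. Then there are a monomial $\mu\to0$ and a constant $c\ne0$ such that $\kappa$ changes $\zeta$ and $L$ by $O(\mu)$, and $D_\kappa\ell=(c+o(1))\mu$ for every model curve $\ell$.
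\end{lem}

\begin{proof}
By \eqref{refB}, $\kappa$ adds to $\zeta$ and to $\log J$ convergent series in $x,y$ without constant term. Let $\mu=e^{-a\zeta}J^b$ be the dominant monomial occurring in them, with coefficients $c_1$ and $c_2$ respectively. Since $\kappa$ preserves $d\zeta\wedge dJ$, we have $ac_1=(b+1)c_2$. As $\ell'\to0$, the defect is $(c_2+\lambda c_1+o(1))\mu$.

If $c_2+\lambda c_1=0$, then $(a+\lambda b+\lambda)c_1=0$. But $a+\lambda b\ge0$ because $\mu\to0$, and $\lambda>0$. So $c_1=c_2=0$, which is impossible.
\end{proof}

If some $\kappa_j\ne\mathrm{id}$, let $\mu$ denote the largest of the corresponding monomials. Each reflection is Lipschitz in $(\zeta,L)$, and each $\kappa_j$ is a word in the reflections. Lemma \ref{kernel} therefore implies:
\begin{equation}\label{nogo}
\text{no model curve has $D_j\ell=o(\mu)$ in every half-strip, for all $j$.}
\end{equation}

We next construct coordinates $(s,r)$, with $s=\zeta+o(t)$ and $r=o(t)$ on $\calE$, in which
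\begin{equation}\label{dih}
\rho'(s,r)=(\bar s+2i\theta_0,\bar r),\qquad\rho''(s,r)=(\bar s+2i(\theta_0+\alpha),\bar r),
\end{equation}
up to exponentially small errors. If $\lambda$ is irrational, then $x$ and $y$ are both exponentially small, and we take $s=\zeta$, $r=L-i\vartheta$.

Let $\lambda$ be rational. Apply Lemma \ref{limit} with $m=1$ to a model curve along which $|y|\asymp t^{-1/p}$. It shows that $\xi/\zeta$ converges in $\hat\C$. Lemma \ref{linear}, with $a=0$, then gives $\xi=b\zeta+o(t)$ and $\beta_j=b(\theta_j-\theta_0)$. Here $b>0$, since the $\beta_j$ are not all equal and $\re\xi>0$. By \eqref{xi}, at $x=0$ every $g\in G$ acts on $\xi/b+i\theta_0$ as it does on $\zeta$, up to $o(1)$.

In particular, if $\sigma',\sigma''$ are the maps of $y$ induced by $\rho',\rho''$, then $\sigma''\sigma'$ is a parabolic germ. By the sectorial normalization theorem \cite[Section 21]{IY}, it has a Fatou coordinate $s\sim\xi/b$ on the petal about $\arg\xi=\pi/2$. In this coordinate it is the translation by $2i\alpha$, and $s$ has an asymptotic expansion in powers of $y$ and $\log y$.

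The part $\re s>C$ of the petal projects onto a punctured disk, on which $\sigma'$ induces an anticonformal involution. We linearize this involution, which changes $s$ by a constant and an exponentially small periodic function. Then $\sigma'(s)=\bar s+2i\theta_0$ and $\sigma''(s)=\bar s+2i(\theta_0+\alpha)$. By reflection, $y$ and $R$ become holomorphic functions of $s$ in a right half-plane, and $R'(s)$ is asymptotic to a constant times a power of $s$. Put
$$r=\zeta-s-\lambda^{-1}\log(R'(s)/c_0),$$
where the constant $c_0$ makes the logarithm asymptotically real.

By \eqref{symp}, at $x=0$ each reflection takes the form $e^{-\lambda\zeta}dR=c_0e^{-\lambda(s+r)}ds$ to minus its conjugate. Hence $\rho'$ and $\rho''$ send $r$ to $\bar r$ plus a constant, and the constant is zero by \eqref{refB}. This gives \eqref{dih}.

The curves $r=\text{const}\in\mathbb R$ are model curves. Near them, a change in $r$ corresponds to a change in $L$ of the same size if $\lambda$ is irrational, and smaller by a factor comparable to $t$ if $\lambda$ is rational. We shall translate between the two coordinates without further comment.

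\begin{lem}\label{small}
If some $\kappa_j\ne\mathrm{id}$, then $\mu$ is exponentially small.
\end{lem}

\begin{proof}
Otherwise $\lambda$ is rational and $\mu=y^l$. Here $l>p$, since $\kappa_j$ moves $\xi$ by $o(1)$. The map $\kappa_j$ changes $r$ by $(\mathrm{const}+O(|y|^{1/2}))\,y^{l-p}$. A boundary point on the line $\theta_j$ is fixed by $\rho_j'\kappa_j$. So at such points
$$\im r=t^a(\tilde\beta_j+o(1)),\qquad a=1-l/p<0,$$
with real constants $\tilde\beta_j$.

It follows that $\im r=O(t^a)$ in $W$, and that $r=O(t^{1-\delta})$ on a ray in $W$. By Lemma \ref{limit}, such a bound holds on all of $\calE$, with a smaller $\delta$. Thus the error terms above are $O(t^{-\delta})$, and so are the functions $\Theta_j-\theta_j$.

We can now apply Lemma \ref{linear} to $\Phi=r$. Its convergence hypothesis follows from Lemma \ref{limit} for the model curves $r=\tilde bM+c$, where $\tilde b$ is the slope determined by the $\tilde\beta_j$. We obtain $\tilde\beta_j=\tilde\beta_0+\tilde b(\theta_j-\theta_0)$. The model curve
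$$r=\tilde bM(\zeta)+i(\tilde\beta_0-\tilde b\theta_0)\zeta^a$$
therefore has all its defects $o(t^a)$ in the coordinate $r$, that is, $o(\mu)$ in the coordinate $L$. This contradicts \eqref{nogo}.
\end{proof}

\subsection{The proof in case (B)}
By Lemma \ref{small} and \eqref{dih}, every $\rho_j$ has the form $(\bar s+2i\theta_j,\bar r)+O(e^{-\eps t})$. So $\im r$ is exponentially small on $\d W$. By \eqref{decay} and Lemma \ref{limit}, we have $r=c+O(e^{-\eps t})$ on $\calE$, for some real $c$. Thus $(s,\eta)=(s,r-c)$ is a normal chart, with all $c_j=1$.

Let $\nu_0>0$ be the exponent of $\mu$, and put $\nu_0=\infty$ if all $\kappa_j=\mathrm{id}$. Fix a large $N$, with $N>\nu_0$ if $\nu_0$ is finite. We call an approximant \textit{good} if its defects under $\rho'$ and $\rho''$ are $O(e^{-Nt})$. The defects $D_j\gamma$ of a good approximant are those caused by the $\kappa_j$, up to $O(e^{-Nt})$. In particular they are $O(e^{-\nu t})$ for all $\nu<\min(\nu_0,N)$.

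\smallskip
\textit{Step 1: Correction.} If the defects $D',D''$ of $\gamma$ under $\rho',\rho''$ are $O(e^{-\nu t})$, then there is a good approximant $\gamma+O(e^{-\nu't})$, for every $\nu'<\nu$.

Indeed, since $\rho'$ is an involution, \eqref{lin} gives
$$D'(s)+\overline{D'(\bar s+2i\theta_0)}=O(e^{-(\nu+\eps)t}).$$
Up to such an error, $D'$ is therefore imaginary on $\im s=\theta_0$. Likewise $D''$ is imaginary on $\im s=\theta_0+\alpha$. Take $\nu'$ close to $\nu$ with $\nu'\alpha\notin\pi\Z$. Using the Fourier transform, we find a holomorphic function $\chi=O(e^{-\nu't})$ in the strip between these lines, with $2i\im\chi$ equal to $D'$ and $D''$ on the two sides. Continue $\chi$ to wide domains by reflection, losing a factor $1+|\im s|$. The defects of $\gamma+\chi$ are $O(e^{-(\nu+\eps/2)t})$, and we iterate.

In particular, starting from $\gamma=0$, we obtain a good approximant.

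\smallskip
\textit{Step 2: Homogeneous terms.} Let $\gamma$ be good, and suppose that $h=\eta-\gamma(s)$ has exponent $\nu<\min(\nu_0,N)$ on $\calE$. By Lemma \ref{limit}, $|h|=e^{-\nu t+o(t)}$ uniformly. By \eqref{lin}, $h$ is real on $\d W$ up to an exponentially small relative error.

Lemma \ref{PL} shows that the argument of $\Phi=he^{\nu(s-i\theta_0)}$ converges. Hence $\nu(\theta_j-\theta_0)\in\pi\Z$ for all $j$, that is, $\nu\alpha\in\pi\Z$. So $\im\Phi$ is exponentially small on $\d W$. By \eqref{decay} and Lemma \ref{limit},
$$h=c\,e^{-\nu(s-i\theta_0)}+O(e^{-(\nu+\delta)t})$$
on $\calE$, with $c$ real. The main term is real on both $\im s=\theta_0$ and $\im s=\theta_0+\alpha$. We add it to $\gamma$ and apply Step 1. This gives a good approximant for which $h$ has a larger exponent.

The possible exponents $\nu$ lie in $(\pi/\alpha)\Z$. After finitely many steps, $h$ therefore has exponent at least $\min(\nu_0,N)$.

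\smallskip
\textit{Step 3: $\nu_0=\infty$.} Suppose that $\nu_0$ is finite, and let $\gamma$ be the result of Step 2. The leading part of $D_j\gamma$ is obtained by evaluating the series defining $\kappa_j$ along the curve $\eta=0$. So $e^{\nu_0s}D_j\gamma$ has an expansion. For $\Phi=he^{\nu_0(s-i\theta_0)}$, which is subexponential, \eqref{lin} gives
$$\im\bigl(e^{-i\nu_0(\theta_j-\theta_0)}\Phi\bigr)=t^a(\tilde\beta_j+O(t^{-\delta}))$$
at the boundary points of the line $\theta_j$. Here $t^ae^{-\nu_0t}$ is the size of $\mu$, translated to the coordinate $\eta$.

Assume first that $\nu_0\alpha\notin\pi\Z$. By Lemma \ref{limit}, $\Phi/s^a$ has a limit $c\in\hat\C$. If $c=\infty$, then Lemma \ref{PL} shows that $\arg\Phi$ converges, which forces $\nu_0\alpha\in\pi\Z$. So $c$ is finite, and $\im(ce^{-i\nu_0(\theta_j-\theta_0)})=\tilde\beta_j$ for all $j$. The curve $\gamma+cs^ae^{-\nu_0(s-i\theta_0)}$ then has defects $o(t^ae^{-\nu_0t})$, contradicting \eqref{nogo}.

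Assume next that $\nu_0\alpha\in\pi\Z$. The phase factors are then $\pm1$, and we absorb them in the $\tilde\beta_j$. By Lemmas \ref{limit} and \ref{linear}, we have $\tilde\beta_j=\tilde\beta_0+\tilde b(\theta_j-\theta_0)$. The curve
$$\gamma+\bigl(\tilde bM(s)+i(\tilde\beta_0-\tilde b\theta_0)s^a\bigr)e^{-\nu_0(s-i\theta_0)}$$
again contradicts \eqref{nogo}.

\smallskip
Thus all $\kappa_j=\mathrm{id}$. As $N$ is arbitrary, Step 2 provides the approximants required in Lemma \ref{unfold}, and \eqref{goal} follows. q.e.d.

\subsection{The proof of Theorems \ref{local} and \ref{global}}
Consider an end in case (A) or (B). By \eqref{goal}, the boundary points on an interior line lie on the analytic curve $\theta=A_j(t)/2$. Along this curve $F=P$, so $\nabla u=0$ and the whole curve lies in $K$. The walls are analytic graphs by Lemma \ref{chart}. All these functions are holomorphic and convergent in a half-strip, so their derivatives tend to $0$.

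In case (O), Lemma \ref{caseO} shows that $\d W$ lies on finitely many Puiseux curves. In the same way, each of them either belongs to $\d W$ or is disjoint from it for large $t$.

Thus $W$ consists of finitely many regions between such curves, and Lemma \ref{area} shows that their openings are positive. There are finitely many ends, and they are disjoint. The two walls of one end cannot meet on the cylinder for arbitrarily large $t$, since the end would then be cyclic. This proves Theorem \ref{local}.

Theorem \ref{global} follows by compactness. For the description of $S$, we use that $\d S^*$ has zero area and that $\Lap Q>0$ almost everywhere on $S^*$. q.e.d.

\end{document}
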